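\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\J{\mathsf J}
\newcommand\Jsl{\mathsf J_{\mathrm{sl}}}
\newcommand\vv{\mathsf v}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cC{\mathcal C}
\newcommand\cY{\mathcal Y}
\newcommand\one{\mathbf 1}
\newcommand\tG{\widetilde G}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\p}{P}
\DeclareMathOperator{\I}{I}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
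\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Linear formulae for rank zero DT invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective Calabi--Yau 3-fold. We give a closed formula, in terms of Pandharipande--Thomas invariants, for every Donaldson--Thomas invariant counting 2-dimensional sheaves on $X$. There is no condition on the class, the polarisation or the Picard rank, and no inequality of Bayer--Macr\`i--Toda type is used.

Without strictly slope-semistable sheaves the formula is \emph{linear} in the PT invariants. If moreover the support is an ample divisor, it is also linear in the Gopakumar--Vafa invariants.

A second formula shows that the count of slope-semistable sheaves is linear in the PT invariants for every class. So in Picard rank one, every DT invariant counting 2-dimensional sheaves is an explicit finite linear combination of PT invariants.
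\end{abstract}
\maketitle

\section{Introduction}

Throughout, $X$ is a smooth complex projective 3-fold with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$, and $H$ is an ample divisor. Divisor classes and curve classes have degrees $\deg D=D.H^2$ and $\deg\beta=\beta.H$. We write $\J(\gamma)\in\Q$ for the generalised Donaldson--Thomas (DT) invariant of Joyce and Song \cite{JS}, taken with respect to $H$-Gieseker stability. Our aim is to compute it from curve counts for an arbitrary class
\begin{equation}\label{class}
\vv=(0,D,\beta,m)\in K(X)
\end{equation}
with $D\neq0$. We may assume that $D$ is effective, since otherwise $\J(\vv)=0$. The slope of $\vv$ is $\nu(\vv)=\deg\beta/\deg D$.

Two kinds of explicit formula are known. The first goes back to the work of Denef and Moore \cite{DM} on the OSV conjecture, and writes $\J(\vv)$ as a sum of products of a rank one DT invariant and a Pandharipande--Thomas (PT) invariant. Toda \cite{To1} proved it for $\Pic(X)=\Z H$ and Feyzbakhsh \cite[Theorem 1.1]{F} in any Picard rank. Its range was enlarged in \cite[Appendix A]{AFKPS}. It assumes the Bayer--Macr\`i--Toda (BMT) inequality \cite{BMT}, and it only reaches classes whose $\ch_3$ is close to maximal.

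The second \cite[Theorem 1.2]{F} builds on \cite{FT} and reaches all classes, assuming the BMT inequality and $\Pic(X)=\Z H$. It is a non-linear recursion, which expresses $\J(\vv)$ through PT invariants and rank zero invariants of smaller degree. Versions suited to computation are developed in \cite{AFKPS,AFKP,AKP}; see also \cite{AFKPS2}. For arbitrary $X$, Li, Liu, Perry and Zhao \cite{LLPZ} proved a modified BMT inequality and deduced from \cite{FT} that $\J(\vv)$ is a universal polynomial in rank one invariants. That polynomial is the output of an algorithm.

We give a closed formula for all $X$, $H$ and $\vv$. It is built from a single linear transform of the PT series.

\medskip
\textbf{The transform.} Let $\p_{m,\beta}$ count stable pairs $\cO_X\to F$ with $[F]=\beta$ and $\chi(F)=m$ \cite{PT}, and put
\[
\PT_\beta=\sum_m\p_{m,\beta}\,q^m\in\Q(\!(q)\!),\qquad \PT=\sum_\beta\PT_\beta\,y^\beta .
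\]
For $B\in H^2(X,\Q)$, divisor classes $S,D$ and a curve class $\beta$, set
\[
A(B,D,\beta)=H.\big(\beta+\tfrac12D^2-BD\big),\qquad e(S,D,\beta)=S.\big(\beta+\tfrac12D^2+\tfrac12SD\big)\in\Z .
\]
Let $N$ be a positive even integer. Put $N_s=N^{4^s}$, and define Laurent polynomials $\lambda_i(A;z)$ by
\[
\sum_{i\ge0}\lambda_i(A;z)\,T^i=\prod_{a=-N}^{\lfloor A\rfloor}\big(1-z^{-a}T\big)^N .
\]
For any series $Z=\sum_\beta Z_\beta\,y^\beta$ with $Z_\beta\in\Q(\!(q)\!)$ we define the finite sum
\begin{equation}\label{Lambda}
\Lambda^N_{B_0,D,\beta_0}(Z)=\sum_{r\ge1}\ \sum_{D_1,\dots,D_r}\ \sum_{i_1,\dots,i_r\ge1}\ \Big(\prod_{s=1}^r\lambda_{i_s}\big(A_s;q^{N_s}\big)\,q^{e_s}\Big)\,Z_{\beta_r}.
\end{equation}
Here $D_1=D,D_2,\dots,D_r$ are effective classes with $\deg D_1>\dots>\deg D_r>0$, and with $n_s=i_sN_s$,
\begin{align*}
B_s&=B_{s-1}+n_sH, & A_s&=A(B_{s-1},D_s,\beta_{s-1}),\\
\beta_s&=\beta_{s-1}+n_sHD_s, & e_s&=e(n_sH,D_s,\beta_{s-1}).
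\end{align*}
Given the class \eqref{class} and a divisor class $L$, we choose the starting data by
\begin{equation}\label{start}
e^L+\vv=e^{L+D}(1,0,-\beta_0,-m_0),\qquad B_0=L+D-\nu(\vv)H,
\end{equation}
and we set
\begin{equation}\label{Y}
Y(e^L,\vv)=(-1)^{\chi(e^L,\vv)}\,[q^{m_0}]\ \Lambda^N_{B_0,D,\beta_0}(\PT),
\end{equation}
where $[q^{m_0}]$ takes the coefficient of $q^{m_0}$. This is a finite linear combination of PT invariants. Its coefficients are integers computed from intersection numbers on $X$.

\begin{Thm}\label{thm.linear}
For every class $\vv$ as in \eqref{class} and every $L$, the number \eqref{Y} is independent of the even integer $N\gg0$. Its stable value has the following properties.
\begin{enumerate}
\item[(i)] If there is no strictly slope-semistable sheaf of class $\vv$, then
\[
\chi(e^L,\vv)\,\J(\vv)=Y(e^L,\vv).
\]
\item[(ii)] If $D$ is ample, $Y(e^L,\vv)$ is unchanged when $\PT$ is replaced by $\log\PT$ in \eqref{Y}.
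\end{enumerate}
\end{Thm}

The Euler pairing $\chi(e^L,\vv)$ is non-zero for at least one of $L=0,H,2H$, so (i) determines $\J(\vv)$. Each coefficient of $\log\PT$ is a finite linear combination of the Gopakumar--Vafa invariants $n_{g,\beta}$, as defined in \cite[Section 3]{PT}. Hence (i) and (ii) together write $\J(\vv)$ as a finite linear combination of the $n_{g,\beta}$. For 1-dimensional sheaves, a linear relation with $\log\PT$ follows from Toda's product formula \cite{To2,Br}.

\medskip
\textbf{Strictly semistable classes.} In general $\J$ is obtained from $Y$ by a logarithm. Let $w$ run through the rank zero classes with effective $\ch_1$ and slope $\nu(\vv)$, and introduce variables with $x^wx^{w'}=(-1)^{\chi(w,w')}x^{w+w'}$. Any $\gamma\in K(X)$ can be written as $\sum a_ie^{L_i}$ with $a_i\in\Q$. We extend \eqref{Y} by
\begin{equation}\label{Ygamma}
1+\sum_wY(\gamma,w)\,x^w=\prod_i\Big(1+\sum_wY(e^{L_i},w)\,x^w\Big)^{a_i},
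\end{equation}
which turns out to depend only on $\gamma$. Write $\overline\chi(w)=\chi(\cO_X,w)/\deg\ch_1(w)$.

\begin{Thm}\label{thm.all}
For every class $\vv$ as in \eqref{class} and every $\gamma\in K(X)$,
\[
\chi(\gamma,\vv)\,\J(\vv)=\sum_{\substack{r\ge1,\ w_1+\dots+w_r=\vv\\ \overline\chi(w_1+\dots+w_i)\,\ge\,\overline\chi(\vv)\ \forall i}}\frac{(-1)^{r-1+\sum_{i<j}\chi(w_i,w_j)}}{s}\ \prod_{i=1}^rY(\gamma+w_{i+1}+\dots+w_r,\,w_i),
\]
where $s$ is the number of $i\in\{1,\dots,r\}$ with $\overline\chi(w_1+\dots+w_i)=\overline\chi(\vv)$. Only finitely many terms are non-zero. If $X$ has Picard rank one, then
\begin{equation}\label{log}
\sum_w\chi(e^L,w)\,\J(w)\,x^w=\log\Big(1+\sum_wY(e^L,w)\,x^w\Big).
\end{equation}
\end{Thm}

The products in \eqref{log} can themselves be made linear. Let $\Jsl(\vv)$ be the generalised DT invariant counting slope-semistable sheaves, denoted $\J_{\mathrm{ti}}(\vv)$ in \cite{F}.

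\begin{Thm}\label{thm.slope}
For every $X$, $H$ and $\vv$, the invariant $\Jsl(\vv)$ is the finite linear combination of PT invariants given by formula \eqref{slope-formula} below. If $X$ has Picard rank one, this formula computes $\J(\vv)$ for every $\vv$.
\end{Thm}

\subsection*{Method}
As in \cite{FT,F}, we cross walls for a class made of $\vv$ and a very distant line bundle. We use a class of rank one, which keeps every object inside $\Coh(X)$. The wall-crossing identity (Proposition \ref{prop.wcf}) is an ideal sheaf analogue of \cite[Proposition 5.6]{F}. We use it differently in two ways.

First, we only need the far side of the walls to be $q$-adically small. This is a genus bound of Halphen type, and it follows from the classical Bogomolov inequality by Reider's method \cite{Rd}.

Second, we never solve for the invariants $\J$ of smaller degree. We collect all terms whose torsion factors have total first Chern class $D$ in one series $G_D(\beta)$. Along the ray $\beta+nHD$ this series is, after normalisation, an exponential polynomial in $n$. So a finite difference operator recovers it from its values at large $n$. There it equals $-\sum_{\deg D'<\deg D}G_{D'}$ up to a small error. This recursion is linear and ends at $G_0=\PT$. Unwinding it gives \eqref{Lambda}.

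\subsection*{Outlook}
Our formulae replace the product formula of \cite{To1,F}; they do not show that the product formula itself holds in a larger range. They involve curves of very large degree and we do not make the bound $N\gg0$ explicit, so the recursions of \cite{AFKPS,AFKP,AKP} remain better for numerical work. In higher Picard rank, for classes with $\J(\vv)\ne\Jsl(\vv)$, we obtain the closed formula of Theorem \ref{thm.all} for $\J(\vv)$ but not a linear one.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Slope stability \& wall-crossing formula}

We identify the numerical Grothendieck group $K(X)$ with its image under the Chern character. The Euler form $\chi(\gamma,\gamma')=\int\gamma^\vee\gamma'\td_X$ is skew-symmetric. It does not depend on $\ch_3(\gamma)$ when $\gamma'$ has rank zero. Divisor and curve classes are integral classes modulo torsion, and curve counts are summed over the torsion. Effective classes are non-zero by convention. We fix a norm on $H^*(X,\R)$ and write $\val$ for the $q$-adic valuation on $\Q(\!(q)\!)$.

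We use the following standard facts freely.
\begin{enumerate}
\item[(a)] There are finitely many effective divisor or curve classes of bounded degree. The norm of such a class is bounded by a constant times its degree.
\item[(b)] (Hodge index) The form $(L,L')\mapsto H.L.L'$ on $H^2(X,\R)$ has signature $(1,b_2-1)$. In particular $H.L^2\le(\deg L)^2/H^3$.
\item[(c)] A torsion-free sheaf of rank one is a twisted ideal sheaf. Its class is $e^L(1,0,-\beta,-m)$ with $\beta$ effective or zero, and $m\ge-C(\deg\beta)^2$ for a constant $C=C(X,H)$. Indeed a 1-dimensional subscheme of degree $d$ in projective space has $\chi(\cO)\ge d(3-d)/2$ \cite{Go}. If $\p_{m,\beta}\ne0$ then such a sheaf exists: add points to the support of a stable pair.
\item[(d)] (Bogomolov \cite[Theorem 7.3.1]{HL}) A $\mu_H$-semistable torsion-free sheaf of rank two satisfies $H.(\ch_1^2-4\ch_2)\ge0$.
\end{enumerate}

\subsection*{Slope stability}
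A 2-dimensional sheaf $F$ has degree $\deg F=\ch_1(F).H^2$ and slope
\[
\nu(F)=\frac{\ch_2(F).H}{\deg F}\ \in\ \frac1{2\deg F}\,\Z .
\]
A pure such sheaf is slope-(semi)stable if $\nu(F')\,(\le)\,\nu(F)$ for all $F'\subset F$ with $0<\deg F'<\deg F$. Gieseker stability uses the reduced Hilbert polynomial $p(F)$, that is, the pair $(\nu,\overline\chi)$ in the lexicographic order $\prec$. Twisting by $H$ preserves both notions and adds $1$ to slopes. By (a), twisting by any $L$ changes slopes, and so Harder--Narasimhan (HN) slopes, by $O(\|L\|)$.

\begin{Lem}\label{lem.bounded}
Fix $K\ge1$.
\begin{enumerate}
\item[(i)] The slope-semistable sheaves of degree at most $K$, with fixed slope and with $\ch_3$ bounded below, form a bounded family.
\item[(ii)] If $F$ is pure of dimension 2 and degree at most $K$, with HN factors $F_l$ for slope stability, then
\[
\ch_3(F)\le\tfrac12\sum_l\deg(F_l)\,\nu(F_l)^2+O(1),
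\]
where the constant depends only on $X$, $H$ and $K$.
\end{enumerate}
\end{Lem}
\begin{proof}
In (i), $\ch_1$ takes finitely many values. For each of them, the first two coefficients of the Hilbert polynomial are fixed and the third is bounded below, so \cite[Theorem 4.4]{La} applies. In (ii) we may assume that $F$ is slope-semistable. The number $\ch_3(F)-\frac12\deg(F)\nu(F)^2$ is invariant under twisting by $H$, so we may assume $0\le\nu(F)<1$. Then $\nu(F)$ takes finitely many values and (i) bounds $\ch_3(F)$ from above.
\end{proof}

\subsection*{Wall-crossing formula}
Consider the Poisson algebra over $\Q$ with basis $x^\gamma$, $\gamma\in K(X)$, and
\[
x^\gamma x^{\gamma'}=(-1)^{\chi(\gamma,\gamma')}x^{\gamma+\gamma'},\qquad\{x^\gamma,x^{\gamma'}\}=\chi(\gamma,\gamma')\,x^\gamma x^{\gamma'}.
\]
Let $*$ be the product in Joyce's Hall algebra of stack functions on $\Coh(X)$, with the subsheaf as left factor. Let $\one^{ss}_\gamma$ be the characteristic function of the Gieseker semistable sheaves of class $\gamma$. Define $\epsilon_\gamma$ by $1+\sum\one^{ss}_\gamma=\exp\big(\sum\epsilon_\gamma\big)$, summing over the classes with a given reduced Hilbert polynomial.

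\begin{Thm}[{\cite[Theorems 3.11 and 5.14, Definition 5.15]{JS}}]\label{thm.JS}
The $\epsilon_\gamma$ lie in a Lie subalgebra of the Hall algebra which has a Lie algebra morphism $\Psi$ to the above Poisson algebra, with $\Psi(\epsilon_\gamma)=-\J(\gamma)x^\gamma$.
\end{Thm}

By construction $\J(e^H\gamma)=\J(\gamma)$. For $c=e^L(1,0,-\beta,-m)$ we have $\epsilon_c=\one^{ss}_c$ and $\J(c)=\tau\I_{m,\beta}$, where $\tau=\#H^2(X,\Z)_{\mathrm{tors}}$ and $\I_{m,\beta}$ is the DT invariant of ideal sheaves. The DT/PT correspondence \cite[Theorem 1.1]{Br} states that
\begin{equation}\label{DTPT}
\sum_m\I_{m,\beta}\,q^m=\I_0(q)\,\PT_\beta,\qquad\text{where }\ \I_0(q)=\sum_m\I_{m,0}\,q^m\in1+q\Z[\![q]\!].
\end{equation}

An \emph{ordered sequence} $\underline\alpha=(\alpha_1,\dots,\alpha_l)$, $l\ge0$, consists of classes of 2-dimensional Gieseker semistable sheaves with $p(\alpha_1)\succeq\dots\succeq p(\alpha_l)$. Put $|\underline\alpha|=\sum\alpha_i$ and $\underline\alpha!=\prod_p\big(\#\{i:p(\alpha_i)=p\}\big)!$, and define
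\begin{equation}\label{phi}
\phi_\gamma(\underline\alpha)=\frac{(-1)^{\sum_{i<j}\chi(\alpha_i,\alpha_j)}}{\underline\alpha!}\ \prod_{i=1}^l\chi(\gamma+\alpha_{i+1}+\dots+\alpha_l,\,\alpha_i)\,\J(\alpha_i).
\end{equation}
Expanding the exponentials gives
\begin{equation}\label{expand}
\prod_p\exp\Big(-\sum_{p(\alpha)=p}\J(\alpha)\{x^\alpha,\,\cdot\,\}\Big)(x^\gamma)=\sum_{\underline\alpha}\phi_\gamma(\underline\alpha)\,x^{|\underline\alpha|}x^\gamma .
\end{equation}
Here $p$ runs through any set of reduced Hilbert polynomials of degree two, and the $p(\alpha_i)$ lie in that set. Products over $p$ are always taken with $p$ decreasing from left to right.

\section{Walls for rank one classes}

In this section we fix a divisor class $M$, which will be the first Chern class of our rank one sheaves. Let $t\in\Q$.

\begin{Def}\label{def.G}
An \emph{$(M,t)$-decomposition} is a pair $(\underline\alpha,c)$, where $\underline\alpha$ is an ordered sequence with all $\nu(\alpha_i)\le-t$ and
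\[
c=e^{M-D}(1,0,-\beta_c,-m_c),\qquad D=\ch_1|\underline\alpha|,
\]
is the class of a torsion-free sheaf. Its \emph{type} $(D,\beta,m)$ is given by $c+|\underline\alpha|=e^M(1,0,-\beta,-m)$. We set
\[
G^{M,t}_D(\beta)=\sum_m\ \sum_{(\underline\alpha,c)\text{ of type }(D,\beta,m)}(-1)^{\chi(c,|\underline\alpha|)}\,\phi_c(\underline\alpha)\,\p_{m_c,\beta_c}\ q^m .
\]
\end{Def}

Clearly $G^{M,t}_0(\beta)=\PT_\beta$, and twisting by $H$ shows that $G_D^{M+H,t}=G_D^{M,t+1}$.

To handle $\log\PT$ we also need products of these series. A \emph{tuple of type $(D,\beta,m)$} is a finite list of $(M,t)$-decompositions $(\underline\alpha^i,c_i)$ whose types $(D_i,\beta_i,m_i)$ add up to $(D,\beta,m)$ and satisfy $(D_i,\beta_i)\ne(0,0)$. Letting $\alpha$ run through all entries of all the $\underline\alpha^i$, we put
\[
w=\sum_\alpha\alpha,\qquad\sigma=\sum_\alpha\deg(\alpha)\big(-t-\nu(\alpha)\big)\ge0,\qquad\eta=\sum_i\beta_{c_i}+\sum_{i<j}D_iD_j .
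\]
Comparing $\ch_2$ and $\ch_3$ in the definition of the type gives
\begin{gather}
\ch_2(w)=MD-\tfrac12D^2-\beta+\eta,\qquad\text{so}\qquad\deg\eta+\sigma=A(M+tH,D,\beta),\label{ch2}\\
-m-M.\beta=\ch_3(w)+\sum_i\big(\ch_3(c_i)-\tfrac16M^3\big).\label{ch3}
\end{gather}

\begin{Lem}\label{lem.finite}
For fixed $D$ and $\beta$ there are finitely many decompositions, and finitely many tuples, of type $(D,\beta,m)$ with $m$ bounded above. In particular $G^{M,t}_D(\beta)\in\Q(\!(q)\!)$.
\end{Lem}
\begin{proof}
Decompositions with $(D,\beta)=(0,0)$ correspond to integers $m\ge0$, so it is enough to treat tuples. There are finitely many ways to write $D$ as a sum of effective classes. So \eqref{ch2} leaves finitely many possibilities for the slopes $\nu(\alpha)$, for the classes $\beta_{c_i}$ and for the length of the tuple. By Lemma \ref{lem.bounded}(ii) and (c), each $\ch_3(\alpha)$ and each $\ch_3(c_i)$ is bounded above. By \eqref{ch3} they are also bounded below. Now apply Lemma \ref{lem.bounded}(i).
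\end{proof}

Next we describe the objects on the far side of the walls. Let $\cF_t$ consist of $0$ and the pure 2-dimensional sheaves whose HN slopes are at most $-t$. It is closed under subsheaves and extensions. For a sheaf $E$ of rank one with torsion subsheaf $T(E)$, put
\[
\kappa(E)=\deg\big(M-\ch_1(E/T(E))\big).
\]
If $E'\subset E$ also has rank one, then $\kappa(E')\le\kappa(E)+\deg(E/E')$.

\begin{Def}
Let $\cC_t$ be the set of rank one sheaves $E$ with $T(E)\in\cF_t$ and $\kappa(E)\le tH^3$. We call $E\in\cC_t$ a \emph{$t$-core} if it has no proper subsheaf $E'\in\cC_t$ with $E/E'\in\cF_t$. For an integer $K\ge1$, a rank one class $\gamma$ is \emph{$(K,t)$-small} if $M-\ch_1(\gamma)$ is effective or zero and
\[
z_t(\gamma):=t\deg\big(M-\ch_1(\gamma)\big)-\ch_2(\gamma).H\ \le\ \big(K+\tfrac12\big)t .
\]
\end{Def}

The word core is borrowed from \cite{DM}. Subtracting the class of a sheaf in $\cF_t$ does not increase $z_t$, so it preserves smallness.

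\begin{Lem}\label{lem.core}
Fix $K$ and let $t\gg0$. If $E\in\cC_t$ is $(K,t)$-small, then $\kappa(E)\le K$, and exactly one subsheaf $E'\in\cC_t$ with $E/E'\in\cF_t$ is a $t$-core.
\end{Lem}
\begin{proof}
Let $\kappa=\kappa(E)$. The sheaf $E/T(E)$ is small, so (b) and (c) give
\[
t\kappa-\frac{(\deg M-\kappa)^2}{2H^3}\ \le\ z_t(E/T(E))\ \le\ \big(K+\tfrac12\big)t .
\]
The left hand side is concave in $\kappa$. For $t\gg0$ it exceeds $(K+\frac12)t$ at both $\kappa=K+1$ and $\kappa=tH^3$. Hence $\kappa\le K$.

Consider the family of subsheaves $E'\in\cC_t$ with $E/E'\in\cF_t$. It contains $E$. Every member is small, so $\deg(E/E')\le\kappa(E')\le K$. If $E'$ and $E''$ are members, then $E/(E'\cap E'')\subset E/E'\oplus E/E''$ lies in $\cF_t$, and
\[
\kappa(E'\cap E'')\le\kappa(E')+\deg(E/E'')\le2K\le tH^3 .
\]
Thus the family is closed under intersections. As the quotients are pure, a member $E_0$ with $\deg(E/E_0)$ maximal is contained in every member. It is a $t$-core because $\cF_t$ is closed under extensions. No other member $E'$ is a $t$-core, because $E'/E_0\subset E/E_0$ lies in $\cF_t$.
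\end{proof}

\begin{Prop}\label{prop.wcf}
Fix $K$ and let $t\gg0$. Suppose that $\deg\beta-\frac12H.M^2\le(K+\frac12)t$, and that
\[
\Gamma(\beta):=\sum_{\deg D\le K}G^{M,t}_D(\beta)
\]
is non-zero. Then there is a $t$-core of class $e^M(1,0,-\beta,-m)$ with $m=\val\Gamma(\beta)$.
\end{Prop}
\begin{proof}
We work in the Hall algebra in $(K,t)$-small degrees $\gamma$. Let $\one_{\cF}$, $\one_{\cC}$ and $\one_{\mathrm{core}}$ be the characteristic functions of $\cF_t$, of $\cC_t$ and of the $t$-cores. Let $\mathbf I=\sum\epsilon_c$, summed over the rank one classes $c$ with $\deg(M-\ch_1(c))\le K$.

By Lemma \ref{lem.finite}, applied with $\ch_1(\gamma)$ in place of $M$, the class $\gamma$ can be written in only finitely many ways as the class $c$ of a torsion-free sheaf occurring in $\mathbf I$ plus classes of Gieseker semistable sheaves in $\cF_t$. By Lemma \ref{lem.core}, all sums below are therefore finite in degree $\gamma$. The sheaves of class $\gamma$ in $\cC_t$ form the image of finitely many finite type stacks of extensions, and so do those which are not $t$-cores. Hence $\one_{\cC}$ and $\one_{\mathrm{core}}$ are defined by constructible sets.

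The uniqueness of the torsion subsheaf, of the core in Lemma \ref{lem.core} and of the HN filtration gives
\[
\one_{\cF}*\mathbf I=\one_{\cC}=\one_{\mathrm{core}}*\one_{\cF},\qquad\one_{\cF}=\prod_p\exp\Big(\sum_{p(\alpha)=p}\epsilon_\alpha\Big),
\]
where $p$ has slope at most $-t$. Subtracting classes of $\cF_t$ preserves smallness, so we may multiply by $\one_{\cF}^{-1}$. In small degrees we obtain
\[
\one_{\mathrm{core}}=\one_{\cF}*\mathbf I*\one_{\cF}^{-1}=\prod_p\exp\Big(\sum_{p(\alpha)=p}[\epsilon_\alpha,\,\cdot\,]\Big)(\mathbf I).
\]
Take the part of degree $\gamma=e^M(1,0,-\beta,-m)$, which is small, and apply Theorem \ref{thm.JS} to the right hand side. Neither $\phi_c(\underline\alpha)$ nor $\chi(c,|\underline\alpha|)$ depends on $m_c$. So by \eqref{expand} and \eqref{DTPT} the result is
\[
-\tau\,[q^m]\big(\I_0(q)\,\Gamma(\beta)\big)\,x^\gamma .
\]
This is non-zero for $m=\val\Gamma(\beta)$, so $\one_{\mathrm{core}}$ is non-zero in degree $\gamma$.
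\end{proof}

It remains to bound $\ch_3$ of a core. The first estimate uses Reider's method \cite{Rd}; compare \cite{BBMT} for its use on 3-folds.

\begin{Lem}\label{lem.reider}
Fix $K$, let $s\gg0$ and put $j=\lceil3s/2\rceil$. Let $E$ be a $(K,s)$-small $s$-core of class $e^L(1,0,-\beta,-m)$ with $T(E)\in\cF_{4s}$. Then
\[
\ch_3(E)-\tfrac16L^3\le j\deg\beta .
\]
\end{Lem}
\begin{proof}
By Lemma \ref{lem.core}, $\kappa(E)\le K$. So $\deg T(E)\le K$ and $L$ lies in a finite set. Implied constants depend only on $X$, $H$, $M$ and $K$.

\textbf{Step 1.} We claim that $H^2(E(j))=0$. If not, Serre duality gives a non-split extension
\[
0\to\cO_X(-j)\to V\to E\to0 .
\]
The torsion $T(V)$ embeds in $T(E)$, so it has degree at most $K$ and $\ch_2(T(V)).H\le0$. Smallness gives $\ch_2(E).H\ge-(K+\frac12)s$. Thus $\overline V=V/T(V)$ satisfies
\[
\deg\ch_1(\overline V)=-jH^3+O(1),\qquad\ch_2(\overline V).H\ge\tfrac12j^2H^3-O(s).
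\]
By (b), $H.(\ch_1^2-4\ch_2)(\overline V)\le-j^2H^3+O(s)<0$. So by (d), $V$ has a torsion-free quotient $V_1$ of rank one with $\deg\ch_1(V_1)\le-\frac12jH^3+O(1)$.

The composition $\cO_X(-j)\to V_1$ is non-zero. Otherwise $V_1$ would be $E/T(E)$, whose degree is $O(1)$. Hence it is injective, and $E'=\ker(V\to V_1)$ is a subsheaf of $E$ with quotient $Q=V_1/\cO_X(-j)$. We have $Q\ne0$ because the extension does not split, and $\deg Q\le\frac12jH^3+O(1)$.

A non-zero subsheaf of $Q$ has the form $Q'=V_1'/\cO_X(-j)$, where $(V_1')^{\vee\vee}=\cO_X(\Theta-jH)$ for a non-zero effective divisor $\Theta$ with $\deg\Theta\le\deg Q$. So $Q'$ is 2-dimensional, and by (b) and (c),
\[
\nu(Q')\ \le\ \frac{H.\Theta^2}{2\deg\Theta}-j\ \le\ \frac{\deg\Theta}{2H^3}-j\ \le\ -\tfrac34j+O(1)\ <\ -s .
\]
Thus $Q\in\cF_s$. Moreover $\kappa(E')\le K+\deg Q\le sH^3$, so $E'\in\cC_s$. This contradicts the assumption that $E$ is an $s$-core.

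\textbf{Step 2.} A non-zero section of $T(E)(j)$ would give a subsheaf $\cO_\Theta(-j)\subset T(E)$ for a divisor $\Theta$ of degree at most $K$. Its slope is $-j+O(1)>-4s$, which is impossible. As $E/T(E)$ embeds in $\det E$, Step 1 and Kodaira vanishing give
\[
\chi(E(j))\le h^0(E(j))\le h^0\big((\det E)(j)\big)=\chi\big((\det E)(j)\big).
\]
By Riemann--Roch this says $-m-(L+jH).\beta\le0$, which is the claim.
\end{proof}

This estimate loses a constant factor. We obtain the exact leading term by applying it at $s=t/4$ and treating the slopes between $-t$ and $-s$ with Lemma \ref{lem.bounded}.

\begin{Prop}\label{prop.halphen}
Fix integers $k,b\ge1$. There are $C,\varepsilon>0$ with the following property. Let $R\ge1$ and $t\in\frac1b\Z$ with $t\ge CR$. Let $E_1,\dots,E_r$ be $t$-cores of classes $e^M(1,0,-\beta_i,-m_i)$, with $\deg\beta_i>0$ and $\sum\deg\beta_i\le kt+R$. Then
\[
\sum_i(m_i+M.\beta_i)\ \ge\ -\tfrac12kt^2+\varepsilon t-CR^2 .
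\]
\end{Prop}
\begin{proof}
All constants depend only on $X,H,M,k,b$, and not on $r$. We take $C$ large.

\textbf{Step 1.} Put $s=t/4$. Each $E_i$ is $(k,t)$-small, so $\kappa(E_i)\le k$ and $E_i\in\cC_s$. It is also $(4k,s)$-small. Let $E_i'\subset E_i$ be the $s$-core given by Lemma \ref{lem.core}. The quotient $Q_i=E_i/E_i'$ has degree at most $4k$. Its HN slopes lie in $(-t,-s]$. Indeed the kernel of the map from $E_i$ to the last HN factor of $Q_i$ contains $E_i'$, so it lies in $\cC_t$, and $E_i$ is a $t$-core.

Write $\ch(E_i')=e^{L_i}(1,0,-\beta_i',-m_i')$ and $d_i=\deg\beta_i'$. If $E_i'$ is torsion-free, then $d_i\ge0$. If not, then $d_i\ge t-O(1)$, because $T(E_i')\in\cF_t$. Put
\[
d=\sum_id_i,\qquad W'=\sum_i\big(\ch_3(E_i')-\tfrac16L_i^3\big).
\]
Lemma \ref{lem.reider} bounds $W'$ in general. When $d\le t/2$, all $E_i'$ are torsion-free and we can use (a) and (c). This gives
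\begin{equation}\label{Wprime}
W'\le\tfrac25td,\qquad\text{and}\qquad W'\le O(d^2)\ \text{ if }d\le t/2 .
\end{equation}

\textbf{Step 2.} For each HN factor $F$ of each $Q_i$, list the number $-\nu(F)$ exactly $\deg F$ times. Arrange the list as $u_1\ge u_2\ge\cdots$ and extend it by zeros. We have
\[
\deg\beta_i=d_i-\ch_2(Q_i).H+\tfrac12H.(M^2-L_i^2).
\]
The last term is $O(1)$, and it vanishes if $Q_i=0$. If $Q_i\ne0$ then $\deg\beta_i\ge s-O(1)$, so this happens for only $O(1)$ indices. Summing over $i$, and using Lemma \ref{lem.bounded}(ii), we find a constant $C_1$ with
\begin{gather}
d+\sum_lu_l\le kt+C_1R,\label{budget}\\
W:=-\sum_i(m_i+M.\beta_i)=\sum_i\big(\ch_3(E_i)-\tfrac16M^3\big)\le\tfrac12\sum_lu_l^2+W'+O(1).\notag
\end{gather}

\textbf{Step 3.} Let $\Delta=kt-(u_1+\dots+u_k)$. Since $u_1<t$ and $u_1$ has denominator at most $8k$,
\[
\Delta\ge t-u_1\ge\frac1{8kb}.
\]
Put $d'=d+\sum_{l>k}u_l$ and $W''=W'+\frac12\sum_{l>k}u_l^2$. By Step 2,
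\[
d'\le\Delta+C_1R,\qquad W\le\tfrac12kt^2-\tfrac12t\Delta+W''+O(1).
\]
If $\Delta<10kC_1R$, then $d'=O(R)$. So $W''\le O(R^2)$ by \eqref{Wprime}, and we are done.

Suppose $\Delta\ge10kC_1R$, and let $\theta=1-\frac1{5k}\ge\frac45$. By \eqref{budget}, $u_{k+1}\le(kt+C_1R)/(k+1)\le\theta t$. Together with \eqref{Wprime} this gives
\[
W''\le\tfrac12\theta t\,d'\le\tfrac12\theta t(\Delta+C_1R)\le\tfrac12t\Delta\big(1-\tfrac1{10k}\big).
\]
Hence $W\le\frac12kt^2-\frac{t\Delta}{20k}+O(1)$. In both cases $\varepsilon=1/(160k^2b)$ works.
\end{proof}

\section{The linear formula}

We treat $\PT$ and $\log\PT$ together. Let $f(z)=\sum_{r\ge1}f_r(z-1)^r$ be either $z-1$ or $\log z$, and define
\[
\tG^{M,t}_D(\beta)=\sum_{r\ge1}f_r\sum_{\substack{\sum(D_i,\beta_i)=(D,\beta)\\(D_i,\beta_i)\ne(0,0)}}\ \prod_{i=1}^rG^{M,t}_{D_i}(\beta_i).
\]
This is a sum over tuples, and it lies in $\Q(\!(q)\!)$ by Lemma \ref{lem.finite}. We have $\tG^{M,t}_0(\beta)=f(\PT)_\beta$. For $f=z-1$ we have $\tG^{M,t}_D(\beta)=G^{M,t}_D(\beta)$ unless $(D,\beta)=(0,0)$.

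\begin{Lem}\label{lem.exp}
For any divisor class $S$ there are polynomials $h_\eta\in\Q(\!(q)\!)[n]$ of degree at most $2\deg D$ such that
\[
q^{e(nS,D,\beta)}\ \tG^{M+nS,\,t}_D(\beta+nSD)=\sum_\eta h_\eta(n)\,q^{nS.\eta}\qquad\text{for all }n\in4\Z .
\]
The sum is over the finitely many classes $\eta$ of the tuples contributing to $\tG^{M,t}_D(\beta)$, and $h_\eta(0)$ is the contribution of the tuples with that $\eta$. We have $\deg\eta\le A(M+tH,D,\beta)$, and $\deg\eta$ is bounded below in terms of $D$.
\end{Lem}
\begin{proof}
The map $(\underline\alpha,c)\mapsto(\underline\alpha,e^{nS}c)$ is a bijection from $(M,t)$-decompositions to $(M+nS,t)$-decompositions. Let $(\underline\alpha,c)$ have type $(D',\beta',m')$ and put $w=|\underline\alpha|$. The new type is read off from $e^{-M}c+e^{-nS}e^{-M}w$. Since $e^{-M}w=(0,D',\beta_c-\beta'-\frac12D'^2,*)$, it is
\[
\big(D',\ \beta'+nSD',\ m'-e(nS,D',\beta')+nS.\beta_c\big).
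\]
For a tuple we have $\sum_ie(nS,D_i,\beta_i)=e(nS,D,\beta)-nS.\sum_{i<j}D_iD_j$. So a tuple of type $(D,\beta,m)$ goes to one of type $(D,\ \beta+nSD,\ m-e(nS,D,\beta)+nS.\eta)$.

The factors $\J(\alpha)$ and $\p_{m_c,\beta_c}$ do not change. Each $\chi(e^{nS}c,\alpha)$ is an integer-valued polynomial in $n$ of degree at most two, so its parity is constant on $4\Z$. A tuple has at most $\deg D$ entries $\alpha$. By \eqref{phi}, its coefficient is therefore a polynomial in $n\in4\Z$ of degree at most $2\deg D$. The statements on $\eta$ follow from its definition and \eqref{ch2}.
\end{proof}

\begin{Prop}\label{prop.relation}
Fix $M$, an integer $b\ge1$ and a divisor class $D$ of degree $k\ge1$. There are $C,\varepsilon>0$ such that if $R\ge1$, $t\in\frac1b\Z$, $t\ge CR$ and $\|\beta-tHD\|\le R$, then
\[
\val\Big(\tG^{M,t}_D(\beta)+\sum_{\deg D'<k}\tG^{M,t}_{D'}(\beta)\Big)\ \ge\ -\tfrac12kt^2-M.\beta+\varepsilon t-CR^2 .
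\]
Here $D'$ is effective or zero.
\end{Prop}
\begin{proof}
\textbf{Step 1.} We first prove the bound for the sum over all $D'$ with $\deg D'\le k$. Define $\Gamma$ as in Proposition \ref{prop.wcf} with $K=k$. Suppose $G^{M,t}_{D'}(\beta')\ne0$ and $\deg D'\le k$. By \eqref{ch2},
\[
\deg\beta'\ge(t-O(1))\deg D',
\]
and $\deg\beta'>0$ unless $(D',\beta')=(0,0)$. Since $\deg\beta\le kt+O(R)$, a non-zero product of such series with total curve class $\beta$ has total divisor of degree at most $k$. Hence
\[
\sum_{\deg D'\le k}\tG^{M,t}_{D'}(\beta)=\sum_{r\ge1}f_r\sum_{\substack{\beta_1+\dots+\beta_r=\beta\\\deg\beta_i>0}}\Gamma(\beta_1)\cdots\Gamma(\beta_r).
\]
For a non-zero product on the right, Proposition \ref{prop.wcf} gives $t$-cores of classes $e^M(1,0,-\beta_i,-m_i)$ with $m_i=\val\Gamma(\beta_i)$. Proposition \ref{prop.halphen} now gives the bound.

\textbf{Step 2.} It remains to prove the bound for $\tG^{M,t}_{D'}(\beta)$ when $D'\ne D$ is effective of degree $k$. Take a tuple of type $(D',\beta,m)$. We have $A(M+tH,D',\beta)=O(R)$. So \eqref{ch2} shows that $\sigma$ and $\sum\deg\beta_{c_i}$ are $O(R)$, and
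\[
\ch_2(w)=-tHD+O(R),\qquad\ch_2(w).H=-kt-\sigma .
\]
By \eqref{ch3}, (a) and (c), we have $-m-M.\beta\le\ch_3(w)+O(R^2)$.

The class $L=D'-D$ is non-zero of degree zero, so $H.L^2\le-1$ by (b). Put $\ell=\lceil\sigma\rceil+1$ and $S=\lfloor t\rfloor H-\ell L$. Then
\begin{align*}
\ch_3(e^Sw)&=\ch_3(w)+S.\ch_2(w)+\tfrac12S^2.D'\\
&=\ch_3(w)-\tfrac12kt^2-\sigma t-\ell t\,H.L^2+O(R^2)\\
&\ge\ch_3(w)-\tfrac12kt^2+t-O(R^2).
\end{align*}
On the other hand, $w$ is the class of a direct sum $F$ of semistable sheaves of slopes $-t+O(R)$. So the HN slopes of $F\otimes\cO_X(S)$ are $O(R)$, and Lemma \ref{lem.bounded}(ii) gives $\ch_3(e^Sw)\le O(R^2)$. Therefore $m\ge-\frac12kt^2-M.\beta+t-O(R^2)$.
\end{proof}

We now combine the last two results. For use in Section \ref{sec.semistable} we allow a weight. If $\pi$ is a polynomial function on $H^4(X,\Q)$ with coefficients in $\Q(\!(q)\!)$, we write $\pi Z=\sum_\beta\pi(\beta)Z_\beta\,y^\beta$.

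\begin{Prop}\label{prop.limit}
Let $D$ be effective. For all $M$, $t$, $\beta_0$ and $\pi$, as $N\to\infty$ through even integers,
\[
\Lambda^N_{M+tH,\,D,\,\beta_0}\big(\pi f(\PT)\big)\ \longrightarrow\ \pi(\beta_0)\,\tG^{M,t}_D(\beta_0)\qquad q\text{-adically}.
\]
\end{Prop}
\begin{proof}
Write $g^{t'}_{D'}(\beta)=\pi(\beta)\tG^{M,t'}_{D'}(\beta)$. Only finitely many divisor classes occur in \eqref{Lambda}, and $r\le\deg D$. Constants below are independent of $N$ and of the indices $i_s$.

\textbf{Step 1.} For a non-zero term of \eqref{Lambda}, put $t_s=t+n_1+\dots+n_s$, so that $B_s=M+t_sH$. Let $R_s=1+|t_{s-1}|+\|\beta_{s-1}\|$. We claim that
\begin{equation}\label{growth}
R_s^2=O(N_s/N^4).
\end{equation}
This holds for $s=1$, as $N_1=N^4$. Since $A_s=O(R_s)$, we have $\lambda_i(A_s;z)=0$ unless $i=O(N^2R_s)$. Hence $R_{s+1}=O(N^2N_sR_s)$. By induction, $R_{s+1}^2=O(N_s^3)=O(N_{s+1}/N^4)$.

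\textbf{Step 2.} Fix $D_1,\dots,D_s$ and $i_1,\dots,i_{s-1}$. Let $i=i_s\ge0$ vary, and with it $n_s$, $t_s$, $\beta_s$ and $e_s$. Apply Lemma \ref{lem.exp} with $S=H$. For $N\gg0$ it shows that the sequence
\[
i\ \longmapsto\ q^{e_s}\,g^{t_s}_{D_s}(\beta_s)
\]
is a sum of terms $h(i)\,q^{aN_si}$, with integers $-N\le a\le A_s$ and polynomials $h$ of degree less than $N$. If $T$ is the shift $i\mapsto i+1$, such a term is killed by $(1-q^{-aN_s}T)^N$. As $\lambda_0=1$, we obtain the exact identity
\begin{equation}\label{extrapolate}
g^{t_{s-1}}_{D_s}(\beta_{s-1})=-\sum_{i\ge1}\lambda_i(A_s;q^{N_s})\,q^{e_s}\,g^{t_s}_{D_s}(\beta_s).
\end{equation}

\textbf{Step 3.} Let $k=\deg D_s$. By definition $\val\lambda_i(A_s;q^{N_s})\ge-n_sA_s$. So the factor $\lambda_iq^{e_s}$ in \eqref{extrapolate} has valuation at least
\begin{equation}\label{prefactor}
e_s-n_sA_s=M.(\beta_s-\beta_{s-1})+\tfrac12k\big(t_s^2-t_{s-1}^2\big).
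\end{equation}
This equals $\frac12kn_s^2+O(n_sR_s)$, so it is non-negative for $N\gg0$ by \eqref{growth}.

We have $\beta_s-t_sHD_s=\beta_{s-1}-t_{s-1}HD_s=O(R_s)$ and $t_s\ge N_s-R_s$. Thus Proposition \ref{prop.relation} applies to each term of \eqref{extrapolate}, with $b$ the denominator of $t$. Also $\val\pi(\beta)$ is bounded below independently of $\beta$. Adding \eqref{prefactor} to the bound of that proposition, we get
\begin{equation}\label{recursion}
g^{t_{s-1}}_{D_s}(\beta_{s-1})=\sum_{i\ge1}\lambda_i(A_s;q^{N_s})\,q^{e_s}\sum_{\deg D'<\deg D_s}g^{t_s}_{D'}(\beta_s)\ +\ \text{error},
\end{equation}
where the error has valuation at least $\varepsilon N_s-O(R_s^2)\ge\frac12\varepsilon N^4$.

Start from $s=1$. Leave the terms with $D'=0$, which are $\pi(\beta_s)f(\PT)_{\beta_s}$, and apply \eqref{recursion} again to the others with $D_{s+1}=D'$. This stops after at most $\deg D$ rounds and produces exactly \eqref{Lambda}. The errors are only multiplied by factors of non-negative valuation, so their sum tends to zero.
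\end{proof}

For a rank zero class $w$ with effective $\ch_1$, let
\[
\phi_\gamma(w)=\sum\phi_\gamma(\underline\alpha),
\]
summed over the ordered sequences with $|\underline\alpha|=w$ and all $\nu(\alpha_i)=\nu(w)$. The sum is finite by Lemma \ref{lem.bounded}.

\begin{proof}[Proof of Theorem \ref{thm.linear}]
Take $M=L+D$, $t=-\nu(\vv)$ and $\beta_0,m_0$ as in \eqref{start}. Then $M+tH=B_0$ and $\beta_0=LD+\frac12D^2-\beta$, so $A(B_0,D,\beta_0)=0$. For $N\gg0$ the classes $\beta_r$ in \eqref{Lambda} have positive degree by \eqref{growth}, so $\PT$ and $\PT-1$ have the same transform. By Proposition \ref{prop.limit}, the coefficient in \eqref{Y} equals $[q^{m_0}]G^{M,t}_D(\beta_0)$ for $N\gg0$.

By \eqref{ch2}, a decomposition of type $(D,\beta_0,m_0)$ has $\beta_c=0$ and $\sigma=0$. As $\PT_0=1$, it contributes only if $c=e^L$, and then $|\underline\alpha|=\vv$. Hence
\begin{equation}\label{Yphi}
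Y(e^L,\vv)=\phi_{e^L}(\vv).
\end{equation}
A sequence of length at least two in $\phi_{e^L}(\vv)$ gives, by taking a direct sum, a strictly slope-semistable sheaf of class $\vv$. If there is no such sheaf, then $\phi_{e^L}(\vv)=\chi(e^L,\vv)\J(\vv)$. This proves (i).

For (ii), let $D$ be ample and $D=D'+D''$ with $D',D''$ effective. The numbers $a'=H.D.D'$ and $a''=H.D.D''$ are positive. By (b), $H.D'^2\le a'^2/(a'+a'')<a'$, so $H.D'.D''>0$. Thus for a tuple of type $(D,\beta_0,m_0)$ the number
\[
H.\sum_{i<j}D_iD_j=\tfrac12\sum_iH.D_i.(D-D_i)
\]
is positive unless exactly one $D_i$ is non-zero. Since $\deg\eta+\sigma=0$, exactly one $D_i$ is non-zero and all $\beta_{c_i}$ vanish. So the tuple has length one. Therefore $\tG^{M,t}_D(\beta_0)=G^{M,t}_D(\beta_0)$ also for $f=\log$, and Proposition \ref{prop.limit} gives (ii).
\end{proof}

\begin{Rem}
One need not know the effective cone of $X$. Proposition \ref{prop.relation} does not assume that $D$ is effective, and for non-effective $D\neq0$ both sides of Lemma \ref{lem.exp} vanish. So $D_2,\dots,D_r$ in \eqref{Lambda} may run through any fixed finite set of classes of positive degree that contains the effective classes of degree less than $\deg D$.
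\end{Rem}

\begin{Rem}
Here is a check of the signs. Let $X$ be a quintic, $L=0$ and $\vv$ the class of the structure sheaf of a hyperplane section. Then $\chi(\cO_X,\vv)=5$, $\beta_0=H^2$, $m_0=-5$, and only $r=1$ occurs in \eqref{Lambda}. For $n$ a positive multiple of $4$, the lowest term of $q^{e(nH,H,H^2)}\PT_{(n+1)H^2}$ comes from complete intersections of type $(1,n+1)$. It is $h(n)q^{-5}$ with $h(n)=25+\frac{25}2n(n+1)$; see \cite{LR}. So
\[
Y(e^0,\vv)=-\sum_{i\ge1}(-1)^i\binom Nih(iN_1)=h(0)=25 .
\]
This gives $\J(\vv)=5$, as expected from the moduli space $\mathbb P^4$.
\end{Rem}

\section{Strictly semistable classes}\label{sec.semistable}

Fix $\vv$ and put $\nu=\nu(\vv)$. In this section $w$ always denotes a rank zero class with effective $\ch_1$ and slope $\nu$. Let $\Phi$ be the operator in \eqref{expand}, with $p$ running through the reduced Hilbert polynomials of slope $\nu$. Then
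\[
\Phi=1+\sum_w\Phi_w,\qquad\Phi_w(x^\gamma)=\phi_\gamma(w)\,x^wx^\gamma .
\]
By Lemma \ref{lem.bounded}, each $w$ is a sum of classes of semistable sheaves of slope $\nu$ in only finitely many ways. So all products, inverses and logarithms below are finite in each degree $w$.

\begin{Lem}\label{lem.mult}
The classes $e^L$ span $K(X)\otimes\Q$, and $Y(\gamma,w)=\phi_\gamma(w)$ for all $\gamma\in K(X)$.
\end{Lem}
\begin{proof}
The span of the $e^{nL}$, $n\in\Z$, contains all powers of $L$. So the span of all $e^L$ contains all products of divisor classes. These span $H^{\mathrm{even}}(X,\Q)$, because $h^{2,0}=0$ and by the hard Lefschetz theorem.

As a product of exponentials of derivations, $\Phi$ is multiplicative. Hence the logarithm of $\Phi(x^\gamma)/x^\gamma=1+\sum_w\phi_\gamma(w)x^w$ is additive in $\gamma$. The claim follows from \eqref{Yphi} and \eqref{Ygamma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.all}]
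We invert the HN recursion as Reineke does \cite{Rn}. Write $\Phi=\Phi_>\Phi_=\Phi_<$, collecting the factors whose $\overline\chi$ is greater than, equal to and less than $\overline\chi(\vv)$. Let $[\ ]_>$ and $[\ ]_=$ project to the degrees $w$ with $\overline\chi(w)>\overline\chi(\vv)$ and $\overline\chi(w)=\overline\chi(\vv)$. The operator $U=\Phi_>^{-1}$ satisfies $U\Phi=\Phi_=\Phi_<$, so
\[
U=1-[U(\Phi-1)]_>,\qquad\Phi_==1+[U(\Phi-1)]_= .
\]
Iterating the first equation gives $\Phi_=-1=\sum(-1)^{r-1}\Phi_{w_1}\cdots\Phi_{w_r}$. The sum is over the sequences for which $\overline\chi(w_1+\dots+w_i)$ exceeds $\overline\chi(\vv)$ for $i<r$ and equals it for $i=r$. So the part of degree $\vv$ in $\log\Phi_==\sum_s\frac{(-1)^{s-1}}s(\Phi_=-1)^s$ reads
\[
-\J(\vv)\{x^\vv,\,\cdot\,\}=\sum\frac{(-1)^{r-1}}s\,\Phi_{w_1}\cdots\Phi_{w_r},
\]
with the range of summation and the integer $s$ of the theorem. Apply this to $x^\gamma$ and use Lemma \ref{lem.mult}.

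If $X$ has Picard rank one, then $\ch_2(w)=\nu H\ch_1(w)$, so $\chi(w,w')=0$ for all $w,w'$. The factors of $\Phi$ then commute and fix every $x^w$. Hence
\[
\Phi(x^\gamma)=\exp\Big(\sum_w\chi(\gamma,w)\J(w)x^w\Big)\,x^\gamma,
\]
which is \eqref{log}.
\end{proof}

We turn to Theorem \ref{thm.slope}. The invariants $\Jsl(w)$ are defined by applying $-\Psi$ to the logarithm of the characteristic function of the slope-semistable sheaves of slope $\nu$. This function is the product of the $\exp\big(\sum_{p(\alpha)=p}\epsilon_\alpha\big)$ over the $p$ of slope $\nu$. So the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{Jsl}
\log\Phi=-\sum_w\Jsl(w)\{x^w,\,\cdot\,\}.
\end{equation}
In Picard rank one the factors of $\Phi$ commute, so $\Jsl=\J$. We will realise a composition of the operators $\Phi_w$ by a composition of linear transforms.

Write $\bar w=(\ch_1(w),\ch_2(w))$, and let $m_0(L,w)$ be the integer $m_0$ which \eqref{start} attaches to $L$ and $w$. Fix $L$ and $\bar w=(D',\beta')$ with $\deg D'\le k:=\deg D$. For a curve class $\eta$, put
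\[
\eta^+=\eta+LD'+\tfrac12D'^2-\beta' .
\]
If $c=e^L(1,0,-\eta,-m_c)$ and $w$ lifts $\bar w$, then
\begin{equation}\label{add}
\begin{gathered}
c+w=e^{L+D'}\big(1,\,0,\,-\eta^+,\,-(m_c+m_0(L,w)-D'.\eta)\big),\\
\chi(c,w)=\chi(e^L,w)-D'.\eta .
\end{gathered}
\end{equation}
The series
\[
\psi_{L,\bar w}(\eta)=\sum_{w\text{ lifting }\bar w}(-1)^{\chi(e^L,w)}\,\phi_c(w)\,q^{m_0(L,w)}
\]
does not depend on $m_c$. By \eqref{phi} and Lemma \ref{lem.bounded}, it is a polynomial in $\eta$ of degree at most $\deg D'$ with coefficients in $\Q(\!(q)\!)$.

\begin{Def}
Given $\eta$, let $\eta'$ run through the finitely many classes $\eta'\ne\eta$ which are effective or zero and have $\deg\eta'\le\deg\eta$. Choose a divisor class $S$ with $S.\eta'\ne S.\eta$ for all of them, and define $\rho_j\in\Q(q)$ by
\[
\sum_j\rho_jT^j=1-\bigg(1-\prod_{\eta'}\Big(\frac{T-q^{4S.\eta'}}{q^{4S.\eta}-q^{4S.\eta'}}\Big)^{2k+1}\bigg)^{2k+1}.
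\]
With $B=L+D'-\nu H$, we define a linear operator $\cY_{L,\bar w}$ by
\[
(\cY_{L,\bar w}Z)_\eta=(-q)^{D'.\eta}\sum_j\rho_j\,q^{e(4jS,D',\eta^+)}\,\lim_{N\to\infty}\Lambda^N_{B+4jS,\,D',\,\eta^++4jSD'}(Z),
\]
on the series $Z$ for which the limits exist.
\end{Def}

\begin{Lem}\label{lem.product}
Let $\pi$ be a polynomial of degree at most $k-\deg D'$. Then $\cY_{L,\bar w}(\pi\PT)=\pi'\PT$, where $\pi'(\eta)=\pi(\eta^+)\,\psi_{L,\bar w}(\eta)$.
\end{Lem}
\begin{proof}
We have $A(B,D',\eta^+)=\deg\eta$. Apply Proposition \ref{prop.limit} and Lemma \ref{lem.exp} with $f=z-1$ and $t=-\nu$. They show that for $Z=\pi\PT$ the limits exist, and that the factor of $\rho_j$ in the sum over $j$ is
\[
\pi(\eta^++4jSD')\Big(h_\eta(4j)\,q^{4jS.\eta}+\sum_{\eta'}h_{\eta'}(4j)\,q^{4jS.\eta'}\Big).
\]
Here each exponential is multiplied by a polynomial in $j$ of degree at most $2k$. The polynomial $\sum\rho_jT^j$ is divisible by each $(T-q^{4S.\eta'})^{2k+1}$, and it is congruent to $1$ modulo $(T-q^{4S.\eta})^{2k+1}$. So the sum over $j$ equals $\pi(\eta^+)h_\eta(0)$.

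Now $h_\eta(0)$ is the contribution to $G^{L+D',-\nu}_{D'}(\eta^+)$ of the decompositions with $\beta_c=\eta$. By \eqref{ch2} these have $\sigma=0$, and $|\underline\alpha|$ lifts $\bar w$. So \eqref{add} gives $h_\eta(0)=(-q)^{-D'.\eta}\,\psi_{L,\bar w}(\eta)\PT_\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.slope}]
Choose $L$ with $\chi:=\chi(e^L,\vv)\ne0$. For $\bar w_1+\dots+\bar w_r=\bar\vv$, let $D_i=\ch_1(w_i)$ and define $L_i,\eta_i$ by
\[
e^L+w_{i+1}+\dots+w_r=e^{L_i}(1,0,-\eta_i,*).
\]
We claim that
\begin{equation}\label{slope-formula}
\Jsl(\vv)=\frac{(-1)^\chi}{\chi}\sum_{\substack{r\ge1\\\bar w_1+\dots+\bar w_r=\bar\vv}}\frac{(-1)^{r-1}}r\,[q^{m_0}]\Big((-q)^{-\sum_iD_i.\eta_i}\big(\cY_{L_r,\bar w_r}\cdots\cY_{L_1,\bar w_1}\PT\big)_0\Big),
\end{equation}
where $m_0=m_0(L,\vv)$.

We have $\eta_r=0$, and $\eta_{i-1}$ is the class $\eta_i^+$ formed with $(L_i,\bar w_i)$. Apply Lemma \ref{lem.product} $r$ times. Its hypothesis holds at each step, because after $i-1$ steps the weight has degree at most $\sum_{j<i}\deg D_j$. As $\PT_0=1$, we get
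\[
\big(\cY_{L_r,\bar w_r}\cdots\cY_{L_1,\bar w_1}\PT\big)_0=\prod_{i=1}^r\psi_{L_i,\bar w_i}(\eta_i).
\]
By \eqref{add}, the coefficient $[q^{m_0}](\cdots)$ in \eqref{slope-formula} is therefore the coefficient of $x^{e^L+\vv}$ in $\sum\Phi_{w_1}\cdots\Phi_{w_r}(x^{e^L})$, summed over all lifts of the $\bar w_i$. In particular only finitely many $(\bar w_1,\dots,\bar w_r)$ contribute. So the sum in \eqref{slope-formula} is the coefficient of $x^{e^L+\vv}$ in $(\log\Phi)(x^{e^L})$. By \eqref{Jsl} this is $(-1)^\chi\chi\,\Jsl(\vv)$, as claimed.

Finally, each limit in \eqref{slope-formula} is needed only up to a finite power of $q$. Working from the outermost operator inwards, we may replace it by $\Lambda^N$ for any large even $N$. This turns \eqref{slope-formula} into a finite linear combination of the $\p_{m,\beta}$.
\end{proof}

\end{document}
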